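\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\mathsf p}
\newcommand{\uu}{\mathsf u}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Higher moments of integral means of whole-plane SLE]
{Higher moments and large deviations of the generalized integral means of whole-plane SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be the interior whole-plane $\SLE_\kappa$ map, and let $I(r)$ be the integral of $|f'|^p/|f|^q$ over the circle of radius $r$. Duplantier, Ho, Le and Zinsmeister found a four-phase diagram for the growth exponent of $\E(I(r))$ as $r\to1$, and proved it in part of the $(p,q)$-plane. We compute the growth exponent of $\E(I(r)^n)$ for every real order $n>0$, every $(p,q)\in\R^2$ and every $\kappa>0$. We also find the exact exponents of the upper tail of $I(r)$, and show that values below the almost sure bulk spectrum have stretched exponentially small probability. For $\kappa\ge4$ this gives the moments of all real orders and a full large deviation principle. The proofs combine an exact multi-point identity with classical inequalities for univalent functions.
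\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalized integral means}
Let $\mathcal S$ be the class of univalent functions $f$ on the unit disk $\D$ with $f(0)=0$ and $f'(0)=1$. For real $p,q$, the generalized integral means
\[
I(r):=\int_{r\partial\D}\frac{|f'(z)|^p}{|f(z)|^q}\,|dz|,\qquad 0<r<1,
\]
measure both the roughness of $\partial f(\D)$ and the way in which $f(\D)$ extends to infinity. In this article $f=f_0$ is the \emph{interior whole-plane} $\SLE_\kappa$ map, that is, the initial element of the Loewner chain
\[
\partial_t f_t(z)=zf_t'(z)\frac{\lambda(t)+z}{\lambda(t)-z},\qquad e^{-t}f_t\in\mathcal S,
\]
with Schramm's driving function $\lambda(t)=e^{i\sqrt\kappa B_t}$ \cite{Sch}. Here $B$ is a standard Brownian motion and $\kappa>0$.

The growth exponent $\beta(p,q)$ of $\E(I(r))$ is the \emph{average generalized integral means spectrum} of Duplantier, Ho, Le and Zinsmeister \cite{DHLZ}. It involves four functions:
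\begin{align*}
\beta_{\rm tip}(p)&:=-p-1+\tfrac14\big(4+\kappa-\sqrt{(4+\kappa)^2-8\kappa p}\big),\\
\beta_0(p)&:=-p+\tfrac{4+\kappa}{4\kappa}\big(4+\kappa-\sqrt{(4+\kappa)^2-8\kappa p}\big),\\
\beta_{\rm lin}(p)&:=p-\tfrac{(4+\kappa)^2}{16\kappa},\\
\beta_1(p,q)&:=3p-2q-\tfrac12-\tfrac12\sqrt{1+2\kappa(p-q)}.
\end{align*}
The bulk spectrum $\beta_0$ goes back to Duplantier \cite{Dup}, and the tip spectrum to Hastings \cite{Has}. The line $q=2p$, which describes the bounded exterior map, was treated by Beliaev and Smirnov \cite{BS}, whose proof was completed in Ref.~\cite{BDZ}. The spectrum $\beta_1$ was discovered on the line $q=0$ in Refs.~\cite{DNNZ,LY}. Theorem 1.7 of Ref.~\cite{DHLZ} divides the $(p,q)$-plane into four regions, one for each function, and its proof covers a semi-infinite domain. Ho \cite{Ho} enlarged this domain. Complex exponents and drift are discussed in Ref.~\cite{DHNZ}.

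The typical behavior is different. Put
\begin{equation}\label{ppm}
\nu:=\frac1{\sqrt\kappa},\qquad Q:=\frac2{\sqrt\kappa}+\frac{\sqrt\kappa}2,\qquad
p_\pm:=-1+(1+Q^{-2})\big(-1\pm\sqrt{1+2Q^2}\big).
\end{equation}
The tangents to $\beta_0$ at $p_-<0<p_+$ pass through $(0,-1)$. Let $\bar\beta$ be equal to $\beta_0$ on $[p_-,p_+]$ and to these tangents outside. Gwynne, Miller and Sun \cite{GMS} proved that $\bar\beta$ is the almost sure bulk spectrum of chordal SLE, and Johansson Viklund and Lawler \cite{JVL} found the almost sure spectrum at the tip.

These results concern the mean and the typical value of integral means. Our subject is the law of $I(r)$ on the exponential scale: its moments of arbitrary order, and its tails.

\subsection{Main results}
\begin{definition}
The \emph{generalized spectrum of order} $n\in\R$ is, when the limit exists,
\[
\beta^{(n)}(p,q):=\lim_{r\to1^-}\frac{\log\E(I(r)^n)}{\log\frac1{1-r}}.
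\]
\end{definition}
With $p_0:=3(4+\kappa)^2/(32\kappa)$, set
\[
\beta_{\rm bulk}(p):=\begin{cases}\beta_0(p),&p\le p_0,\\ \beta_{\rm lin}(p),&\text{otherwise},\end{cases}
\qquad
\beta_\infty(p,q):=\begin{cases}\beta_1(p,q),&p-q\ge\frac{\kappa^2-16}{32\kappa},\\ \beta_{\rm lin}(p),&\text{otherwise}.\end{cases}
\]

\begin{theorem}\label{thm:moments}
For all $\kappa>0$, $(p,q)\in\R^2$ and real $n>0$, the spectrum $\beta^{(n)}(p,q)$ exists and is the largest of the following terms:
\begin{itemize}
\item[(i)] $n\bar\beta(p)$;
\item[(ii)] $\beta_{\rm bulk}(np)+1-n$, present only if $np\notin(p_-,p_+)$;
\item[(iii)] $\beta_{\rm tip}(np)+1-n$, present only if $p<0$;
\item[(iv)] $\beta_\infty(np,nq)+1-n$.
\end{itemize}
\end{theorem}

\begin{remark}
The section $n=1$ is the four-phase diagram of Ref.~\cite{DHLZ}, in the whole plane. For $n\ge1$ the theorem reads
\[
\beta^{(n)}(p,q)=\max\{n\bar\beta(p),\ \beta(np,nq)+1-n\}.
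\]
The competition between (i) and (ii) is familiar from the random energy model \cite{GD} and from the ``moments of moments'' of log-correlated fields \cite{FK,BK}. Terms (iii) and (iv) come from the tip and from infinity.
\end{remark}

The formula for the upper tail involves one more function, associated with a tip that is itself far from the origin:
\[
\beta_2(p,q):=\begin{cases}\beta_1(p,q)-1-\frac2\kappa\big(1+\sqrt{1+2\kappa(p-q)}\big),&p-q\ge\frac{8+\kappa}{32},\\[2pt]
p-1-\frac{(8+\kappa)^2}{16\kappa},&\text{otherwise}.\end{cases}
\]
Let $\mathcal B_0(n)$ be the largest of the terms (i), (ii) and (iv). If $p<0$, let $\mathcal B_1(n)$ be the largest of (i), (ii), (iii) and $\beta_2(np,nq)+1-n$. If $p\ge0$, let $\mathcal B_1:=\mathcal B_0$. Put
\begin{align*}
J(b)&:=\min_{k\in\{0,1\}}\ \sup_{n>0}\big(nb-\mathcal B_k(n)\big),\\
\beta_{\max}&:=\max\{\bar\beta(p),\,-p-1,\,p-1,\,3p-2q-1\}.
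\end{align*}

\begin{theorem}\label{thm:upper}
For all $\kappa>0$, $(p,q)\in\R^2$ and real $b\ne\beta_{\max}$,
\[
\lim_{r\to1^-}\frac{\log\PP\big(I(r)\ge(1-r)^{-b}\big)}{\log(1-r)}=J(b).
\]
This exponent is finite for $b<\beta_{\max}$ and infinite for $b>\beta_{\max}$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For all $\kappa>0$, $(p,q)\in\R^2$ and $b<\bar\beta(p)$, there is $c>0$ such that, for $r$ close to $1$,
\[
\PP\big(I(r)\le(1-r)^{-b}\big)\le\exp\big(-(1-r)^{-c}\big).
\]
\end{theorem}

\begin{corollary}\label{cor:ldp}
Suppose that $\kappa\ge4$, or that $\kappa<4$ and
\begin{equation}\label{cond}
\bar\beta(p)\ge\max\Big\{-1-\frac{4p}{4+\kappa},\ p-1+\Big(2-\frac\kappa2\Big)(p-q)\Big\}.
\end{equation}
Then $\beta^{(n)}(p,q)=n\bar\beta(p)$ for all $n<0$. Moreover, $\log I(r)/\log\frac1{1-r}$ satisfies the large deviation principle with speed $\log\frac1{1-r}$. Its rate function is $J$ on $[\bar\beta(p),\infty)$ and $+\infty$ elsewhere.
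\end{corollary}

\begin{remark}
One case is left open. If $\kappa<4$ and \eqref{cond} fails, we do not determine the lower tail at levels between the two sides of \eqref{cond}. For $n<0$ we then only obtain $\E(I(r)^n)\le(1-r)^{-n\bar\beta(p)-o(1)}$.
\end{remark}

\subsection{Synopsis}
We do not use the Beliaev--Smirnov equation, or any earlier result on SLE spectra. Section~\ref{sec:multi} gives an exact multi-point identity and replaces $I(r)$ by a sum over a dyadic tree. Section~\ref{sec:functions} puts the spectra in parametric form. Section~\ref{sec:upper} shows that, outside an event of superpolynomially small probability, this sum is controlled by a single vertex of the tree, which yields the upper bounds. Section~\ref{sec:lower} identifies the geometry of $f$ under weighted laws and completes the proofs of Theorems~\ref{thm:moments} and~\ref{thm:upper}. Section~\ref{sec:negative} proves Theorem~\ref{thm:lower} and Corollary~\ref{cor:ldp}. Section~\ref{sec:mfold} deals with $m$-fold transforms and with the limit $n\to\infty$.

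\section{SLE multi-point function}\label{sec:multi}

\subsection{Integrable moments}
Let $\tilde f_t$ be the reverse radial flow, and $H_t$ its centered version:
\begin{equation}\label{flow}
\partial_t\tilde f_t=\tilde f_t\,\frac{\tilde f_t+\lambda(t)}{\tilde f_t-\lambda(t)},\qquad \tilde f_0(z)=z,\qquad H_t:=\tilde f_t/\lambda(t).
\end{equation}
By Loewner's theory \cite[Section 6.1]{Pom}, $|H_t(z)|\le|z|$, and the maps $\hat f_t:=e^t\tilde f_t\in\mathcal S$ converge to $f$ locally uniformly. Moreover,
\begin{equation}\label{markov}
f=e^t\lambda(t)\,F_t\circ H_t\qquad\text{with }F_t\in\mathcal S.
\end{equation}
Write $f[v,w]:=(f(v)-f(w))/(v-w)$, with $f[v,v]:=f'(v)$, and set
\begin{gather*}
R(v,w):=|f[v,w]|\,|1-v\bar w|,\\
d(v):=R(v,v)=(1-|v|^2)|f'(v)|,\qquad M(v):=R(0,v)=|f(v)/v|.
\end{gather*}
Given finitely many real \emph{charges} $\alpha_j$ at points $z_j\in\D$, not necessarily distinct, with total charge $A=\sum\alpha_j$, define the observable
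\begin{equation}\label{X}
X:=\prod_j d(z_j)^{Q\alpha_j}M(z_j)^{-(Q+\nu-A)\alpha_j}\prod_{j,l}R(z_j,z_l)^{-\alpha_j\alpha_l/2}.
\end{equation}
The last product runs over all ordered pairs, including $j=l$.

\begin{proposition}\label{prop:exact}
For all $\kappa>0$ and all real charges,
\[
\E(X)=\prod_j|1-z_j|^{2\nu\alpha_j}(1-|z_j|^2)^{Q\alpha_j}\prod_{j,l}|1-z_j\bar z_l|^{-\alpha_j\alpha_l}.
\]
\end{proposition}

For a single charge $\alpha=\sqrt\kappa\,\gamma$, this is the moduli one-point function on the integrability parabola of Ref.~\cite[Section 4]{DHLZ}. The general identity is the exponential form of Sheffield's reverse coupling of SLE with the free field \cite{She}, in the radial version of Ref.~\cite[Section 5]{MS}; see also Ref.~\cite{KM}. We claim no novelty for the martingale, and include the computation for completeness.

\begin{proof}
Put $w_j=H_t(z_j)$ and $x_j=w_j/(1-w_j)$. Eq.~\eqref{flow} and It\^o's formula give
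\begin{align*}
\mathrm d\log\hat f_t[z_j,z_l]&=-2(x_j+x_l+x_jx_l)\,\mathrm dt,\qquad
\mathrm d\log(1-w_j\bar w_l)=2x_j\bar x_l\,\mathrm dt,\\
\mathrm d\log(1-w_j)&=\big[(1+\tfrac\kappa2)x_j+(2+\tfrac\kappa2)x_j^2\big]\mathrm dt+i\sqrt\kappa\,x_j\,\mathrm dB_t.
\end{align*}
Let $N_t$ be the real part of
\begin{multline*}
Q\sum_j\alpha_j\log\hat f_t'(z_j)-(Q+\nu-A)\sum_j\alpha_j\log\hat f_t[0,z_j]
-\frac12\sum_{j,l}\alpha_j\alpha_l\log\hat f_t[z_j,z_l]\\
+2\nu\sum_j\alpha_j\log(1-w_j)-\frac12\sum_{j,l}\alpha_j\alpha_l\log(1-w_j\bar w_l).
\end{multline*}
With $S=\sum\alpha_jx_j$ and $S_2=\sum\alpha_jx_j^2$, the drifts of the five terms are
\[
-4QS-2QS_2,\quad 2(Q+\nu-A)S,\quad 2AS+S^2,\quad 2(Q-\nu)S+2QS_2,\quad -|S|^2.
\]
They add up to $S^2-|S|^2$. Hence $\mathrm dN_t=-2(\operatorname{Im}S)^2\,\mathrm dt-2\operatorname{Im}S\,\mathrm dB_t$, and $e^{N_t}$ is a local martingale. It is bounded, because $\mathcal S$ is compact and $|w_j|\le|z_j|$. As $t\to\infty$ we have $\hat f_t\to f$ and $w_j\to0$. The identity $\E(e^{N_\infty})=e^{N_0}$, rewritten in terms of $R$, is the claim.
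\end{proof}

\subsection{The dyadic tree}
From now on logarithms are in base $2$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are deterministic. They may depend on $\kappa$, on the exponents and on the charges, but not on the points or on the depth $L$ introduced below.

We have $R(v,w)=|f(v)-f(w)|/\varrho$, where $\varrho=|v-w|/|1-v\bar w|$. Koebe's growth theorem says that $(1+\varrho)^{-2}\le R(v,w)/d(v)\le(1-\varrho)^{-2}$. Separating the cases $\varrho\le\frac12$ and $\varrho>\frac12$, we get $R(v,w)\asymp|f(v)-f(w)|+d(v)+d(w)$. Therefore
\begin{equation}\label{ultra}
\tfrac14d(v)\le R(v,w)\lesssim R(v,v')+R(v',w)\qquad(v,v',w\in\D).
\end{equation}
In particular $M\ge\frac14$, and $\log R(v,w)$ changes by $O(1)$ when $v$ moves a bounded hyperbolic distance. We refer to the latter fact as \emph{distortion}.

To each dyadic arc of $\partial\D$ of length $2\pi2^{-j}$ and midpoint $e^{i\theta}$, attach the \emph{node} $v=(1-2^{-j})e^{i\theta}$, of level $\ell(v)=j$. The nodes form a binary tree rooted at $0$. A node counts as its own ancestor and descendant. A \emph{subtree} is a connected set of nodes. A \emph{tip node} is one whose closed arc contains $1$; there are at most two on each level. If $s(z)$ denotes the level of the last tip ancestor of $z$, then $|1-z|\asymp2^{-s(z)}$.

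Fix a large $L$ and call the nodes of level $L$ \emph{leaves}. Put
\[
u:=p-q,\qquad D:=d/M,\qquad W:=d^pM^{-q}=D^pM^u,\qquad\Sigma_L:=\sum_{\ell(z)=L}W(z).
\]
By distortion, $|\log\Sigma_L|\lesssim L$ and
\begin{equation}\label{discrete}
I(r)\asymp2^{(p-1)L}\Sigma_L\qquad\text{for }2^{-L-1}<1-r\le2^{-L}.
\end{equation}

For $k\in\{0,1\}$ define
\[
Q_k:=Q+2\nu k,\qquad\tau_k(\alpha):=\alpha^2-Q_k\alpha+1-k,
\]
and note that $2\nu<Q_k<2Q$. Suppose that all the charges sit on ancestors of one node $z$. Let $A(i)$ be the total charge on the levels $\ge i$. Let $k(i)=1$ for $i\le s(z)$, and $k(i)=0$ otherwise. Since $|1-v\bar w|\asymp2^{-\ell(v)}$ when $v$ is an ancestor of $w$, Proposition~\ref{prop:exact} gives
\begin{equation}\label{chain}
\log\E(X)=s(z)-\ell(z)+\sum_{i=1}^{\ell(z)}\tau_{k(i)}(A(i))+O(1),
\end{equation}
uniformly for a bounded number of bounded charges. There are $O(2^{j-s})$ nodes with $\ell(z)=j$ and $s(z)=s$, so summing over them cancels the first two terms.

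\section{Spectrum functions}\label{sec:functions}
Let
\[
\pp(\alpha):=Q\alpha-\alpha^2/2,\qquad\uu(\alpha):=\alpha^2/2-\nu\alpha.
\]
The observable \eqref{X} is homogeneous of degree $\uu(A)$ in the variables $R(\cdot,\cdot)$. For a single charge $\alpha$ it equals $D^{\pp(\alpha)}M^{\uu(\alpha)}$. Define
\[
\varphi_k(\pp(\alpha)):=\tau_k(\alpha)\quad(\alpha\le Q_k/2),\qquad
\chi_k(\uu(\alpha)):=\tau_k(\alpha)\quad(\alpha\ge Q_k/2),
\]
and extend both functions to $\R$ by the constant $\tau_k(Q_k/2)$. Solving for $\alpha$ shows that $p_0=\pp(Q/2)$ and
\begin{align*}
\beta_{\rm bulk}(p)&=p-1+\varphi_0(p),&\beta_{\rm tip}(p)&=p-1+\varphi_1(p)\quad(p\le0),\\
\beta_\infty(p,q)&=p-1+\chi_0(u),&\beta_2(p,q)&=p-1+\chi_1(u).
\end{align*}

\begin{definition}
A \emph{phase} is a pair $(k,\alpha)$ with $\alpha\ne Q_k/2$. It is \emph{descending} if $\alpha<Q_k/2$ and \emph{ascending} otherwise. Its \emph{slope} $\sigma$ and \emph{entropy} $\xi$ are
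\begin{align*}
\sigma&=\frac{2\alpha-Q_k}{Q-\alpha}\in(-2,0),&\xi&=\tau_k(\alpha)-\pp(\alpha)\sigma&&\text{(descending)},\\
\sigma&=\frac{2\alpha-Q_k}{\alpha-\nu}\in(0,2),&\xi&=\tau_k(\alpha)-\uu(\alpha)\sigma&&\text{(ascending)}.
\end{align*}
\end{definition}

The line $x\mapsto\xi+\sigma x$ is the tangent to $\varphi_k$, respectively $\chi_k$, at the point of parameter $\alpha$. In both cases $\sigma$ increases with $\alpha$, so these functions are convex and $C^1$. We have $\varphi_1(0)=0$. We have $\chi_1\le\chi_0$, because $\tau_1\le\tau_0$ on $[0,\infty)$. Finally, $\chi_0(0)=\tau_0(2\nu)=0$ if $\kappa\le4$, and $\chi_0(0)=1-Q^2/4<0$ if $\kappa>4$. By convexity, $\xi\le0$ for every ascending phase and every phase with $k=1$. For a descending phase with $k=0$,
\[
\xi=1-\frac{Q\alpha^2}{2(Q-\alpha)},
\]
which is positive exactly when $\pp(\alpha)\in(p_-,p_+)$. Note that $p_+\le p_0$, with equality only for $\kappa=4$.

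Now set
\[
\bar\varphi:=\min_{0<m\le1}\frac{\varphi_0(mp)}m,\qquad\tilde\varphi(x):=\inf_{m\ge1}\frac{\varphi_0(mx)}m.
\]
The derivative of $\varphi_0(mx)/m$ in $m$ is $-\xi/m^2$, where $\xi$ is the intercept of the tangent at $mx$. So the minimum is attained when $mp$ is the point of $[p_-,p_+]$ nearest to $p$. For the tangent at that point,
\begin{equation}\label{barphi}
\bar\varphi=\xi+p\sigma=\bar\beta(p)+1-p,\qquad\xi\ge0.
\end{equation}
Likewise $\tilde\varphi=\varphi_0$ outside $(p_-,p_+)$. On $[p_-,0]$ and $[0,p_+]$, $\tilde\varphi$ follows the tangents to $\varphi_0$ at $p_-$ and $p_+$, which pass through the origin. In particular $\tilde\varphi(np)\le n\bar\varphi$ when $np\in[p_-,p_+]$. Therefore $\mathcal B_k(n)=n(p-1)+T_k(n)$, where
\begin{equation}\label{T}
\begin{aligned}
T_0(n)&:=\max\{\chi_0(nu),\ \tilde\varphi(np),\ n\bar\varphi\},\\
T_1(n)&:=\max\{\chi_1(nu),\ \varphi_1(np),\ \tilde\varphi(np),\ n\bar\varphi\}\quad\text{if }p<0,
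\end{aligned}
\end{equation}
and $T_1:=T_0$ if $p\ge0$. Every term in \eqref{T} is convex and $C^1$ in $n>0$. Also $T_k(0+)=0$, and $T_k(n)/n\to g_{\max}:=\max\{\bar\varphi,-2p,0,2u\}$ as $n\to\infty$. Thus
\[
T_k^*(g):=\sup_{n>0}\big(ng-T_k(n)\big)
\]
is finite and continuous for $g<g_{\max}$, and infinite for $g>g_{\max}$. By \eqref{discrete}, Theorems~\ref{thm:moments} and~\ref{thm:upper} amount to
\begin{align}
\tfrac1L\log\E(\Sigma_L^n)&\longrightarrow\max\{T_0(n),T_1(n)\}&&(n>0),\label{goal1}\\
-\tfrac1L\log\PP(\Sigma_L\ge2^{gL})&\longrightarrow\min\{T_0^*(g),T_1^*(g)\}&&(g\ne g_{\max}).\label{goal2}
\end{align}

\section{Upper bounds}\label{sec:upper}
All nodes now have level at most $L$. An event holds \emph{with overwhelming probability} if its complement has probability $O(2^{-KL})$ for every $K$.

\subsection{Wide nodes}
We first cut the tree into a few pieces on which $|f|$ is essentially constant. Call a node $v$ \emph{wide} if $D(v)\ge1/L$. The root is wide. For a wide node $x$, let $\mathcal T_x$ be the subtree of the nodes whose last wide ancestor is $x$.

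\begin{lemma}\label{lem:wide}
For every $f\in\mathcal S$ and $0<\delta\le1$, at most $O(L\delta^{-2})$ nodes have $D\ge\delta$. In particular there are $O(L^3)$ wide nodes. For $z\in\mathcal T_x$,
\[
M(z)\asymp M(x),\qquad d(z)\lesssim d(x),\qquad M(x)/L\le d(x)\lesssim R(x,z)\lesssim M(x).
\]
\end{lemma}

\begin{proof}
The annulus $\mathcal A=\{\frac14\le|z|\le1-2^{-L-1}\}$ is mapped injectively into a set $\{c\le|w|\le C4^L\}$. By distortion and a change of variables,
\[
\sum_{v\ne0}D(v)^2\lesssim\iint_{\mathcal A}|f'/f|^2\lesssim L,
\]
which proves the first claim. If $w$ has level at least $2$ and parent $v$, integrating $f'/f$ gives $\big|\log|f(w)|-\log|f(v)|\big|\lesssim D(w)$. The path from $x$ to $z$ has at most $L$ nodes after $x$, each with $D<1/L$. Since $M\asymp1$ on levels $0$ and $1$, and $M\asymp|f|$ off the root, we get $M(z)\asymp M(x)$. The other bounds follow from $D(z)\le D(x)$ and from \eqref{ultra} with $v'=0$.
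\end{proof}

\subsection{Reduction to a single node}
The next lemma takes the place of the independence that is available for branching random walks.

\begin{lemma}\label{lem:branch}
Fix $\alpha\in\R$ and $\eps>0$, and let $V:=d^{\pp(\alpha)}M^{-(Q+\nu)\alpha}$. With overwhelming probability, for all $j\le L$ and all subtrees $\mathcal T$ simultaneously,
\[
\sum_{z\in\mathcal T,\ \ell(z)=j}V(z)\le2^{\eps L}\max_{v\in\mathcal T,\ \ell(v)\le j}V(v)\,2^{\tau_0(\alpha)(j-\ell(v))}.
\]
\end{lemma}

\begin{proof}
Given $K$, fix an integer $N\ge2(K+3)/\eps$. Let $h=\lceil\eta L\rceil$, where $\eta>0$ will be chosen below. Take a node $v$ of level $l\le j-h$. Call descendants $z_1,\dots,z_N$ of $v$ at level $j$ \emph{separated} if their ancestors at level $l+h$ are not tip nodes and have pairwise disjoint closed arcs. For such a tuple, put charge $\alpha$ at each $z_i$ and charge $-N\alpha$ at $v$. With $a_i=R(v,z_i)/d(v)$ and $a_{ii'}=R(z_i,z_{i'})/d(v)$, Eq.~\eqref{X} becomes
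\[
X=\prod_i\frac{V(z_i)}{V(v)}\ \prod_ia_i^{N\alpha^2}\prod_{i<i'}a_{ii'}^{-\alpha^2}.
\]
By \eqref{ultra}, $a_i\ge\frac14$ and $a_{ii'}\lesssim a_i+a_{i'}\lesssim a_ia_{i'}$. Each index lies in only $N-1$ pairs, so
\[
X\gtrsim\prod_iV(z_i)/V(v).
\]

Since the total charge is zero, in Proposition~\ref{prop:exact} we may divide each factor $|1-\cdot|$ of the first product by $|1-v|$, and each of the other factors by $2^{-l}$. The ratios $|1-z_i|/|1-v|$ and $2^l|1-z_i\bar z_{i'}|$, $i\ne i'$, lie between $c2^{-h}$ and $C$. Also $2^l|1-v\bar z_i|\asymp1$. Hence
\[
\E(X)\lesssim2^{C_Nh}\,2^{N(j-l)(\alpha^2-Q\alpha)},
\]
with $C_N$ independent of $\eta$. There are at most $2^{N(j-l)}$ tuples, so
\begin{equation}\label{tuples}
\E\sum_{\rm separated}\ \prod_{i=1}^N\frac{V(z_i)}{V(v)2^{\tau_0(\alpha)(j-l)}}\lesssim2^{C_Nh}.
\end{equation}

Choose $\eta\le\min\{1/C_N,\eps/4\}$. Call a descendant $w$ of $v$ at level $l+h$ \emph{heavy} if the sum of $V$ over all the descendants of $w$ at level $j$ exceeds $2^{\eps L/2}V(v)2^{\tau_0(\alpha)(j-l)}$. Among any $3N+2$ heavy nodes, one can select $N$ that are not tip nodes and have pairwise disjoint closed arcs. The sum in \eqref{tuples} then exceeds $2^{N\eps L/2}$, which has probability $O(2^{-(K+2)L})$. By a union bound, outside an event of probability $O(2^{-KL})$, every pair $(v,j)$ has fewer than $3N+2$ heavy nodes.

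Assume this. Let $\mathcal M$ be the maximum in the statement. For $v\in\mathcal T$, let $S(v)$ be the sum of $V$ over the descendants of $v$ in $\mathcal T$ at level $j$. Then
\[
S(v)\le2^{h+\eps L/2}\mathcal M+\sum_{w\in\mathcal T\text{ heavy for }(v,j)}S(w).
\]
This also holds, with an empty sum, when $j-h<\ell(v)\le j$. Iterating at most $1/\eta$ times from the top of $\mathcal T$, we bound the total by a constant times $2^{3\eps L/4}\mathcal M$.
\end{proof}

\begin{proposition}\label{prop:single}
For every $\eps>0$, with overwhelming probability,
\[
\Sigma_L\le2^{\eps L}\max_vW(v)\,2^{\bar\varphi(L-\ell(v))}.
\]
\end{proposition}

\begin{proof}
By Section~\ref{sec:functions}, there are $m\in(0,1]$ and $\alpha\le Q/2$ with $\pp(\alpha)=mp$ and $\tau_0(\alpha)=m\bar\varphi$. On each $\mathcal T_x$, the ratio $W^m/V$ is constant up to bounded factors, by Lemma~\ref{lem:wide}. Use $\sum W\le(\sum W^m)^{1/m}$ over the leaves in $\mathcal T_x$, apply Lemma~\ref{lem:branch} with $m\eps/2$ in place of $\eps$, and sum over the $O(L^3)$ wide nodes.
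\end{proof}

\subsection{Moments of the maximum}
Let $\mathcal C(t,s,j)$ be the random set of nodes $z$ with $\ell(z)=j$ and $s(z)=s$ whose last wide ancestor has level $t$. We write $\lessapprox$, $\gtrapprox$ and $\approx$ for bounds that hold up to a fixed power of $L$. A maximum over the empty set is $0$.

\begin{proposition}\label{prop:max}
Let $k=1$ if $p<0$ and $s>t$, and let $k=0$ otherwise. For every $n>0$,
\[
\E\Big(\max_{z\in\mathcal C(t,s,j)}W(z)^n\Big)\lessapprox2^{jT_k(n)}.
\]
\end{proposition}

\begin{proof}
Choose $m\ge1$ with $\varphi_0(mnp)\le mT_k(n)$. This is possible because the infimum defining $\tilde\varphi(np)$ is attained if $p\ne0$, while $T_k(n)\ge n$ if $p=0$. Choose $A_1\ge Q_k/2$ and $A_3\le Q/2$ with
\[
\uu(A_1)\ge nu,\quad\tau_k(A_1)=\chi_k(nu),\quad\pp(A_3)=\min\{mnp,p_0\},\quad\tau_0(A_3)=\varphi_0(mnp).
\]
If $k=1$, let $s'=s$ and let $A_2<0$ solve $\pp(A_2)=np$; then $A_3\le A_2$. If $k=0$, let $s'=t$ and $A_2=A_3$. For a node $z$ of level $j$, let $x$ and $y$ be its ancestors at levels $t$ and $s'$. Put the charges $A_1-A_2$, $A_2-A_3$, $A_3$ at $x$, $y$, $z$, and set
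\[
U(y):=M(x)^{nu}\big(d(y)/d(x)\big)^{np}.
\]

Suppose that $z\in\mathcal C:=\mathcal C(t,s,j)$. By Lemma~\ref{lem:wide}, $W(z)^n\approx U(y)(d(z)/d(y))^{np}$, and every variable $R(\cdot,\cdot)$ in $X$ that involves $0$ or $x$ is $\approx M(x)$. The exponent of $R(y,z)$ is $-(A_2-A_3)A_3\ge0$, so we may bound this variable from below by $d(y)/4$. By homogeneity,
\[
X\gtrapprox M(x)^{\uu(A_1)}\Big(\frac{d(y)}{d(x)}\Big)^{\pp(A_2)}\Big(\frac{d(z)}{d(y)}\Big)^{\pp(A_3)}
\gtrsim U(y)\Big(\frac{d(z)}{d(y)}\Big)^{mnp}.
\]
The last step uses $M\ge\frac14$ and, if $mnp>p_0$, the facts that $y=x$ and $d(z)\lesssim d(x)$.

Now sum $\E(X)$ over all nodes with $\ell(z)=j$ and $s(z)=s$, using \eqref{chain}. If $k=0$, then $A(i)\ge0$ for $i\le s$, so $\tau_1$ may be replaced by $\tau_0$ there. In both cases each level $i\le s'$ contributes at most $T_k(n)$, and each later level at most $mT_k(n)$. Let $S(y)$ be the sum of $(d(z)/d(y))^{mnp}$ over the descendants $z\in\mathcal C$ of $y$. Summing over the level-$s'$ ancestors $y$ of $\mathcal C$, we obtain
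\[
\E\sum_yU(y)S(y)\lessapprox2^{(s'+m(j-s'))T_k(n)},\qquad\E\sum_yU(y)\lessapprox2^{s'T_k(n)}.
\]
The second bound comes from the same computation with $z=y$. Finally $\max_{\mathcal C}W^n\lessapprox\sum_yU(y)S(y)^{1/m}$, and H\"older's inequality bounds the expectation of this sum by
\[
\Big(\E\sum_yU(y)\Big)^{1-1/m}\Big(\E\sum_yU(y)S(y)\Big)^{1/m}\lessapprox2^{jT_k(n)}.\qedhere
\]
\end{proof}

Since $n\bar\varphi\le T_k(n)$, the variable $2^{\bar\varphi(L-j)}\max_{\mathcal C(t,s,j)}W$ has $n$-th moment $\lessapprox2^{LT_k(n)}$, where $k$ does not depend on $n$. There are $O(L^3)$ triples $(t,s,j)$. Together with Proposition~\ref{prop:single} and $\log\Sigma_L\lesssim L$, this gives the upper bound on the moment in \eqref{goal1}. Markov's inequality, with $n$ chosen separately for $k=0$ and $k=1$, gives the upper bound on the probability in \eqref{goal2}.

\section{Lower bounds}\label{sec:lower}

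\subsection{Geometry under the weighted law}
An \emph{itinerary} is an ordered pair of phases $(k_1,A_1)$, $(k_2,A_2)$, with slopes $\sigma_1,\sigma_2$ and entropies $\xi_1,\xi_2$, such that:
\begin{itemize}
\item the second phase is descending, $k_1\ge k_2$ and $\xi_1\le0$;
\item $k_1=k_2$ if the first phase is ascending.
\end{itemize}
Fix an itinerary, a number $t\in(0,1)$, and integers $l=l_L$ with $l/L\to t$. Let $s_L$ be $0$, $l$ or $L$ according as $(k_1,k_2)$ is $(0,0)$, $(1,0)$ or $(1,1)$. Let $\mathcal Z_L$ be any deterministic set of $\asymp2^{L-s_L}$ leaves with $s(z)=s_L+O(1)$.

Let $\mathsf h$ be the continuous function on $[0,1]$ with $\mathsf h(0)=0$, slope $\sigma_1$ on $[0,t]$ and slope $\sigma_2$ on $[t,1]$. For a leaf $z$ with ancestors $z_0,\dots,z_L$, put $r_{ij}:=\log R(z_i,z_j)$. Call $z$ \emph{$\delta$-regular} if
\[
\Big|r_{ij}/L-\max_{[i/L,\,j/L]}\mathsf h\Big|\le\delta\qquad\text{for all }0\le i\le j\le L.
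\]
Let $X_z$ be the observable with charges $A_1-A_2$ at $z_l$ and $A_2$ at $z$. Let $\PP_z$ be the law with density $X_z/\E(X_z)$. Weighting by a one-point martingale, and then reading off the derivative from the free field coupling, is a method of Ref.~\cite{GMS}. Here we need the geometry along the whole branch.

\begin{lemma}\label{lem:rigid}
For every $\delta>0$, if $L$ is large, each $z\in\mathcal Z_L$ is $\delta$-regular with $\PP_z$-probability at least $\frac12$.
\end{lemma}

\begin{proof}
\emph{i) A test charge.} Add a charge $\theta$ at $z_i$. This increases $\log X_z$ by $\theta\Psi_i+O(\theta^2L)$, where
\[
\Psi_i=Qr_{ii}-(Q+\nu-A_1)r_{0i}-(A_1-A_2)(r_{il}-r_{0l})-A_2(r_{iL}-r_{0L}).
\]
By \eqref{chain}, it increases $\log\E(X_z)$ by $\theta\psi_i+O(\theta^2L+1)$, where $\psi_i=\sum_{j=1}^i(2A(j)-Q_{k(j)})$. Taking $\theta=\pm L^{-1/2}$, we get $\E_z\big(2^{\pm(\Psi_i-\psi_i)/\sqrt L}\big)\lesssim1$. So for large $L$, with $\PP_z$-probability at least $\frac12$,
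\begin{equation}\label{potential}
|\Psi_i-\psi_i|\le L^{2/3}\qquad\text{for all }i\le L.
\end{equation}
We show that, for large $L$, \eqref{potential} implies $\delta$-regularity for every $f\in\mathcal S$.

\emph{ii) The limiting tree.} Take any sequence of triples $(L,f,z)$ satisfying \eqref{potential}, with $L\to\infty$. By distortion and the Arzel\`a--Ascoli theorem, along a subsequence $r_{\lfloor xL\rfloor\lfloor yL\rfloor}/L$ converges uniformly to a symmetric Lipschitz function $\rho(x,y)$ on $[0,1]^2$, with $\rho(0,0)=0$. It suffices to prove that $\rho(x,y)=\max_{[x,y]}\mathsf h$ for $x\le y$. By \eqref{ultra},
\begin{equation}\label{ultra2}
\rho(x,x)\le\rho(x,y)\le\max\{\rho(x,x'),\rho(x',y)\}.
\end{equation}
Goluzin's inequality \cite[Section 3.2]{Pom}, applied to $1/f(1/\zeta)$, shows that for points $v_a\in\D$ and real $c_a$ with $\sum c_a=0$,
\[
\Big|\sum_{a,b}c_ac_b\log|f[v_a,v_b]|\Big|\le-\sum_{a,b}c_ac_b\log|1-v_a\bar v_b|.
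\]
In the limit this yields
\begin{equation}\label{goluzin}
-\sum_{a,b}c_ac_b\,\rho(x_a,x_b)\le2\sum_{a,b}c_ac_b\min\{x_a,x_b\}.
\end{equation}

Let $\mathbb T$ be the set of pairs $(x,a)$ with $a\ge\rho(x,x)$, where $(x,a)$ and $(y,a)$ are identified if $a\ge\rho(x,y)$. Call $a$ the \emph{height}. By \eqref{ultra2}, $\mathbb T$ is a real tree, with length given by the variation of height. Each point has one upward ray, and the rays from $(x,a)$ and $(y,a')$ merge at height $\max\{a,a',\rho(x,y)\}$. Thus every geodesic first goes up and then goes down. The path $P(x):=(x,\rho(x,x))$ satisfies
\[
\operatorname{dist}(P(x),P(y))=2\rho(x,y)-\rho(x,x)-\rho(y,y)\le2|x-y|,
\]
by the two-point case of \eqref{goluzin}.

Place the charges $Q+\nu-A_1$, $A_1-A_2$, $A_2$ at $P(0)$, $P(t)$, $P(1)$. For $\zeta\in\mathbb T$, let $\Psi(\zeta)$ be $Q$ times the height of $\zeta$, minus the sum over these three charges of the charge times the height at which its ray merges with that of $\zeta$. By \eqref{potential},
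\begin{equation}\label{slopes}
\Psi\circ P\ \text{ has slope }\ 2A_1-Q_{k_1}\text{ on }[0,t],\quad 2A_2-Q_{k_2}\text{ on }[t,1].
\end{equation}
Also place a charge $Q-\nu$ at the upper end of $\mathbb T$, so that the total charge is $2Q$. Differentiating $\Psi$ upwards and downwards then gives a single rule:
\begin{equation}\label{rule}
\text{at unit speed, $\Psi$ changes at the rate (total charge ahead)}-Q.
\end{equation}
Here ``ahead'' means in the component of $\mathbb T\setminus\{\zeta\}$ into which $\zeta$ is moving.

\emph{iii) The path $P$ is injective.} The slopes in \eqref{slopes} are not zero. So $P$ is injective on $[0,t]$ and on $[t,1]$, and it traces a geodesic on each. If both phases are descending, $\Psi\circ P$ is strictly decreasing and we are done.

Otherwise $k_1=k_2=k$ and $A_1>Q_k/2>A_2$. Suppose that $P(x)=P(y)$ with $x<t<y$. Let $\Lambda>0$ be the distance from this point to $P(t)$, and let $\Gamma:=\Psi(P(t))-\Psi(P(x))>0$. The segment from $P(x)$ to $P(t)$ lies on both geodesics. While one moves along it towards $P(t)$, neither $P(0)$ nor $P(1)$ is ahead. So \eqref{rule} gives
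\[
\Gamma\le(A_1-A_2-\nu)\Lambda.
\]
On the other hand, by \eqref{slopes},
\[
S:=\frac1{t-x}+\frac1{y-t}=\frac{2(A_1-A_2)}\Gamma.
\]
Apply \eqref{goluzin} at $x,t,y$ with the coefficients $-1/(t-x)$, $S$, $-1/(y-t)$. It reads $S^2\Lambda\le2S$, that is, $\Gamma\ge(A_1-A_2)\Lambda$. This is a contradiction.

\emph{iv) Direction and speed.} Thus $P$ traces a single geodesic. During phase $i$, the marked points ahead carry total charge $A_i$, and the upper end is ahead exactly when $P$ goes up. Let $\omega\in[0,2]$ be the speed of $P$, which is defined almost everywhere. We compare \eqref{slopes} with \eqref{rule}.

Where $P$ goes up, $2A_i-Q_{k_i}=\omega(A_i-\nu)$. Then $(2-\omega)(A_i-\nu)=Q_{k_i}-2\nu>0$. So $A_i>\nu$, the phase is ascending, and $\omega=\sigma_i$.

Where $P$ goes down, $2A_i-Q_{k_i}=\omega(A_i-Q)$. Then $(2-\omega)(Q-A_i)=2Q-Q_{k_i}>0$. So $A_i<Q$, the phase is descending, and $\omega=-\sigma_i$.

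Hence the height of $P$ is $\mathsf h$. Finally, $\rho(x,y)$ is the greatest height on the geodesic from $P(x)$ to $P(y)$, which is $\max_{[x,y]}\mathsf h$.
\end{proof}

\subsection{Counting regular leaves}
Write $\xi^\pm:=\max\{\pm\xi,0\}$.

\begin{proposition}\label{prop:count}
For every $\eps>0$ and all large $L$, with probability at least
\[
2^{-L(t\xi_1^-+(1-t)\xi_2^-+\eps)},
\]
the number of $\eps$-regular leaves in $\mathcal Z_L$ is at least $2^{L((1-t)\xi_2^+-\eps)}$.
\end{proposition}

\begin{proof}
Let $\delta$ be much smaller than $\eps$, and let $N$ be the number of $\delta$-regular leaves in $\mathcal Z_L$. For such a leaf, substitution in \eqref{X} gives
\[
\tfrac1L\log X_z=t\big(\tau_{k_1}(A_1)-\xi_1\big)+(1-t)\big(\tau_{k_2}(A_2)-\xi_2\big)+O(\delta).
\]
By \eqref{chain}, $\sum_{z\in\mathcal Z_L}\E(X_z)\asymp2^{l\tau_{k_1}(A_1)+(L-l)\tau_{k_2}(A_2)}$. Lemma~\ref{lem:rigid} therefore yields
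\begin{equation}\label{EN}
\E(N)=2^{L(t\xi_1+(1-t)\xi_2+O(\delta))}.
\end{equation}

We claim that, with overwhelming probability,
\begin{equation}\label{maxN}
N\le2^{L((1-t)\xi_2^++O(\delta))}.
\end{equation}
We first count the level-$l$ ancestors of the regular leaves, and then the regular leaves below each of them. There are three cases.
\begin{itemize}
\item A phase with $k=1$ allows only $O(1)$ choices.
\item At the end of an ascending phase, $D(z_l)\ge2^{-O(\delta L)}$. By Lemma~\ref{lem:wide}, there are at most $2^{O(\delta L)}$ choices.
\item For a descending phase $(0,\alpha)$, apply Lemma~\ref{lem:branch} to the subtree formed by the paths that are being counted. Up to factors $2^{O(\delta L)}$, $M$ is constant on it and $d$ is multiplied by $2^\sigma$ at each level. If the phase lasts $j$ levels, the number of choices is thus at most
\[
2^{O(\delta L)}\max_{0\le i\le j}2^{i(\tau_0(\alpha)-\pp(\alpha)\sigma)}=2^{j\xi^++O(\delta L)}.
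\]
\end{itemize}
Since $\xi_1\le0$, this proves \eqref{maxN}.

If $\xi_2\le0$, then \eqref{EN}, \eqref{maxN} and $N\le2^L$ give the required lower bound on $\PP(N\ge1)$.

Let $\xi_2>0$. For a level-$l$ ancestor $y$ of $\mathcal Z_L$, consider the observable with the single charge $A_1$ at $y$. It equals $2^{Lt(\tau_{k_1}(A_1)-\xi_1)+O(\delta L)}$ if $y$ has a regular descendant. Its expectations sum over $y$ to $O(2^{l\tau_{k_1}(A_1)})$. Hence $\PP(N\ge1)\le2^{L(t\xi_1+O(\delta))}$. It follows that the event $\{N<2^{L((1-t)\xi_2-\eps)}\}$ contributes negligibly to \eqref{EN}. By \eqref{maxN}, its complement has probability at least $2^{L(t\xi_1-O(\delta))}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:moments} and \ref{thm:upper}}
Call a line $n\mapsto ng-c$ \emph{attained} if, for every $\eps>0$ and all large $L$,
\[
\PP\big(\Sigma_L\ge2^{(g-\eps)L}\big)\ge2^{-(c+\eps)L}.
\]
This property is preserved by limits in $(g,c)$, by decreasing $g$ and by increasing $c$.

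To a phase, attach the line with $c=\xi^-$, and with $g=u\sigma$ if the phase is ascending or $g=p\sigma+\xi^+$ if it is descending. Evaluate $W=D^pM^u$ on regular leaves. Proposition~\ref{prop:count} then shows that \emph{every convex combination of the two lines of an itinerary is attained}. In particular the line of each phase is attained: a descending phase may follow $(1,0)$, and an ascending phase $(k,\alpha)$ may precede $(k,0)$.

Fix $n>0$. Any supporting line of $T_k$ at $n$ is a convex combination of the tangents of at most two terms that achieve the maximum in \eqref{T}. By Section~\ref{sec:functions}, and by \eqref{barphi} for the last term, each of these tangents is the line of a phase, or a limit of such lines as $\alpha$ tends to $Q/2$ or $Q_1/2$. (If $p=0$, the term $\tilde\varphi(np)=0$ never achieves the maximum.) Take the two terms in the order in which they are listed in \eqref{T}. If the horizontal tangent of $\varphi_0$ comes first, approximate it by ascending phases; this is possible because it is also a tangent of $\chi_0$.

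For $T_0$, the two phases always form an itinerary. So all supporting lines of $T_0$ are attained, and so is their limit as $n\to0$. Thus $n\mapsto ng-T_0^*(g)$ is attained for every $g<g_{\max}$. Taking a limit, this also holds for $g=g_{\max}$ if $T_0^*(g_{\max})$ is finite.

For $T_1$, the only pairs that are not itineraries consist of the term $\chi_1$ followed by a phase with $k=0$. In that case both tangents lie below $T_0$, because $\chi_1\le\chi_0$. Their combination $n\mapsto ng-c$ then satisfies $T_0^*(g)\le c$, and it is attained by the previous paragraph. So all supporting lines of $T_1$ are attained too, and $n\mapsto ng-T_1^*(g)$ is attained for every $g<g_{\max}$.

A supporting line at $n$ gives $\E(\Sigma_L^n)\ge2^{LT_k(n)-o(L)}$. The continuity of $T_k^*$ on $(-\infty,g_{\max})$ gives $\PP(\Sigma_L\ge2^{gL})\ge2^{-LT_k^*(g)-o(L)}$ there. With Section~\ref{sec:upper}, this proves \eqref{goal1} and \eqref{goal2}. \qed

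\section{Lower tail and negative moments}\label{sec:negative}
Proposition~\ref{prop:count} produces the bulk contribution with probability $2^{-o(L)}$. We now repeat this experiment in many short time intervals. Fix $\eta\in(0,1/36)$ and put $\delta:=2^{-\lceil\eta L\rceil}$. In this section, the constants $C$, $C'$ and those in the exponents $O(\cdot)$ depend only on $\kappa,p,q$.

\subsection{One trial}
\begin{lemma}\label{lem:trial}
Let $v$ be a node, not a tip node, with $2^{-\ell(v)}\asymp|1-v|\asymp y$ for some $y\in[\delta^{36},\delta^5]$. Let $E_v$ be the event that
\[
\sum_z\big(2^{-L}|H_\delta'(z)|\big)^p\ge2^{(\bar\varphi-C\eta)L},
\]
where the sum runs over the leaves $z$ below $v$ with $1-|H_\delta(z)|\ge\delta^3$. For a suitable $C$ and all large $L$, $\PP(E_v)\ge\delta^{1/6}$, uniformly in $v$.
\end{lemma}

\begin{proof}
By passing to subsequences, we may assume that $\ell(v)/L\to t\in[5\eta,36\eta]$. Apply Proposition~\ref{prop:count} to the leaves below $v$, with $l=\ell(v)$. As first phase take $(1,0)$, for which $\xi_1=0$ and $\sigma_1=-Q_1/Q<-1$. By \eqref{barphi}, we can take a second phase with $k_2=0$, $\xi_2\ge0$ and $p\sigma_2+\xi_2\ge\bar\varphi-\eta$. Choose $\eps$ small. Then, with probability at least $2\delta^{1/6}$, there is a set of leaves $z$ below $v$ with
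\[
\sum d(z)^p\ge2^{(\bar\varphi-O(\eta))L},\qquad|f(z)-f(v)|\le R(v,z)\le\delta^5.
\]
Suppose also that $1-|H_\delta(v)|\ge\delta^2/2$. In \eqref{markov} we then have $(1-|w|^2)|F_\delta'(w)|\gtrsim\delta^4$ at $w=H_\delta(v)$. By the growth theorem, $H_\delta(z)$ lies within hyperbolic distance $O(\delta)$ of $w$. So $1-|H_\delta(z)|\ge\delta^3$ and $d(z)=2^{-L}|H_\delta'(z)|\delta^{O(1)}$, and $E_v$ holds.

It remains to estimate the probability of the extra assumption. Write $H_s(v)=e^{i\Theta_s-Y_s}$, so that
\[
\mathrm d\Theta=-\frac{\sin\Theta}{\cosh Y-\cos\Theta}\,\mathrm ds-\sqrt\kappa\,\mathrm dB_s,\qquad
\mathrm dY=\frac{\sinh Y}{\cosh Y-\cos\Theta}\,\mathrm ds.
\]
Here $|\Theta_0|\lesssim\delta^5$ and $\delta^{36}\lesssim Y_0\lesssim\delta^5$. Let $\tau^*$ be the time at which the increasing process $Y$ reaches $\delta^2$. Before $\tau^*$, whenever $\Theta$ is within $\delta^2$ of $2\pi\mathbb Z$, $\log Y$ grows at a rate $\gtrsim\delta^{-4}$. So the total time spent there is $O(\delta^4L)$.

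Let $\phi\ge0$ be the even $2\pi$-periodic $C^1$ function with $\phi(0)=0$ and $\phi''=\pi\delta^{-2}\mathbf 1_{[-\delta^2,\delta^2]}-1$ on $[-\pi,\pi]$. Then $\phi'(x)\sin x\ge0$ and $\phi(\Theta_0)\le\pi|\Theta_0|$. It\^o's formula gives, for every $s$,
\[
0\le\E\big(\phi(\Theta_{\tau^*\wedge s})\big)\le O(\delta^2L)-\tfrac\kappa2\,\E(\tau^*\wedge s).
\]
Hence $\PP(\tau^*>\delta)=O(\delta L)$, which is less than $\delta^{1/6}$ for large $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
\emph{i) Favorable times.} For $x\in(0,2\pi)$, let $\Theta_t(x)$ solve
\[
\mathrm d\Theta=-\cot(\Theta/2)\,\mathrm dt-\sqrt\kappa\,\mathrm dB_t,\qquad\Theta_0=x,
\]
until it is killed at $0$ or $2\pi$. The surviving points form an interval $(a_t,b_t)$. The map $H_t$ extends by reflection across the corresponding arc, and $H_t(e^{ix})=e^{i\Theta_t(x)}$ there. Differentiating in $x$ gives $\Theta_t'(x)\ge e^{t/2}$. So the surviving length at time $1$ is at most $2\pi e^{-1/2}<4$.

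Let $\mathcal E$ be the event that, for both $\Delta=\delta$ and $\Delta=\delta^{18}$, the oscillation of $\sqrt\kappa B$ is at most $\Delta^{1/3}$ on every subinterval of $[0,2]$ of length $\Delta$. For large $L$, $\PP(\mathcal E^c)\le\exp(-\delta^{-1/4})$. The drift of $\Theta$ is at least $-2/\Theta$. So on $\mathcal E$, a point with $\Theta_t>3\Delta^{1/3}$ is not killed at $0$ during $[t,t+\Delta]$, and similarly at $2\pi$. As $\Theta_t'\ge1$, such a time interval removes a length of at most $6\Delta^{1/3}$.

Call a multiple $t<1$ of $\delta^{18}$ \emph{favorable} if $b_t-a_t\ge4$ and
\[
\Theta_t(a_t+\delta^{36})\le3\delta^6\qquad\text{or}\qquad\Theta_t(b_t-\delta^{36})\ge2\pi-3\delta^6.
\]
Let $t_1$ be the first favorable time, and $t_{i+1}$ the first favorable time $\ge t_i+\delta$. These are stopping times. Consider the steps of duration $\delta^{18}$ that start with surviving length at least $4$. Together they remove a length greater than $2$. On $\mathcal E$, those starting at unfavorable times remove at most $2\delta^{36}$ each, and so less than $1$ in total. The others are covered by the intervals $[t_i,t_i+\delta]$. Hence, on $\mathcal E$, there are at least $\delta^{-1/3}/6$ times $t_i$.

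\emph{ii) The trial at a favorable time.} Let $t=t_i$. By symmetry, assume the first alternative, and put $\vartheta(x):=\Theta_t(a_t+x)\ge x$. Within the range $\delta^{36}\le x\le\delta^5$, $\vartheta$ increases from at most $3\delta^6$ to at least $\delta^5$. The mean value theorem in logarithmic coordinates gives an $x$ in this range with
\[
y:=\vartheta(x)\in[\delta^{36},\delta^5],\qquad x\vartheta'(x)\ge y/32.
\]
By reflection, $\vartheta$ is univalent on the disk of center $x$ and radius $x$, where it omits $0$. By Koebe's one-quarter theorem, $1\le\vartheta'(x)\le4y/x\le4\delta^{-31}$, and the image contains the disk of center $y$ and radius $y/128$.

Choose, as a function of the past, a node $v$ of level $\log(1/y)+O(1)$ all of whose descendants lie in $\{e^{i\zeta}:|\zeta-y|<y/256\}$. It satisfies the hypotheses of Lemma~\ref{lem:trial}. By Koebe's distortion theorem, each leaf $z$ below $v$ equals $H_t(z^*)$ for a point $z^*$ with
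\[
|H_t'(z^*)|\asymp\vartheta'(x),\qquad1-|z^*|\asymp2^{-L}/\vartheta'(x).
\]
Say that trial $i$ \emph{succeeds} if $E_v$ holds for the flow $\hat H$ driven by $B_{t+\cdot}-B_t$. The outcome is known at time $t_i+\delta$. Given the past at time $t_i$, success has probability at least $\delta^{1/6}$.

\emph{iii) Conclusion.} Suppose that a trial succeeds. By \eqref{markov} at time $t+\delta$, and since $H_{t+\delta}=\hat H_\delta\circ H_t$, each leaf $z$ counted in $E_v$ satisfies
\[
W(z^*)=\big(2^{-L}|\hat H_\delta'(z)|\big)^p\,\delta^{O(1)}.
\]
Each $z^*$ lies within hyperbolic distance $O(\eta L)$ of a leaf. Since $H_t$ contracts hyperbolic distances, each leaf is used in this way at most $2^{O(\eta L)}$ times. By distortion, $\Sigma_L\ge2^{(\bar\varphi-C'\eta)L}$. Therefore
\[
\PP\big(\Sigma_L<2^{(\bar\varphi-C'\eta)L}\big)\le\exp(-\delta^{-1/4})+(1-\delta^{1/6})^{\delta^{-1/3}/6}\le2\exp(-\delta^{-1/6}/6).
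\]
Take $\eta$ small and use \eqref{discrete} and \eqref{barphi}. \qed

\subsection{Proof of Corollary \ref{cor:ldp}}
We first check that $T_k'(0+)=\bar\varphi$. Since $\chi_1\le\chi_0$, and $\tilde\varphi(np)\le n\bar\varphi$ for small $n$, only two terms need attention. The term $\varphi_1(np)$ vanishes at $n=0$ with slope $-pQ_1/Q$. The term $\chi_0(nu)$ is negative at $n=0$ if $\kappa>4$, and vanishes there with slope $(2-\kappa/2)u$ if $\kappa\le4$. Condition \eqref{cond} says that both slopes are at most $\bar\varphi$. For $\kappa\ge4$, a discriminant computation gives
\[
\tau_0(\alpha)+\frac{Q_1}Q\,\pp(\alpha)=\frac{\kappa}{2(4+\kappa)}\alpha^2+2\nu\alpha+1\ge0\qquad(\alpha\in\R),
\]
so that $\bar\varphi\ge-pQ_1/Q$. For $\kappa=4$ we also have $\tau_0\ge0$, and hence $\bar\varphi\ge0$.

It follows that $J(\bar\beta(p))=0$, and that $J$ is strictly increasing on $[\bar\beta(p),\beta_{\max})$. It is also continuous there, and left-continuous at $\beta_{\max}$. The tail estimates of Theorems~\ref{thm:upper} and~\ref{thm:lower} thus give the large deviation upper bound and, by taking differences, the lower bound on intervals. In particular $\log I(r)/\log\frac1{1-r}\to\bar\beta(p)$ in probability, which bounds $\E(I(r)^n)$ from below for $n<0$. The matching upper bound follows from Theorem~\ref{thm:lower} and $|\log\Sigma_L|\lesssim L$. \qed

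\section{$m$-fold and universal spectra}\label{sec:mfold}
For a nonzero integer $m$, let $f^{[m]}(z)=f(z^m)^{1/m}$ be the $m$-fold transform, defined outside the disk when $m<0$. As observed in Ref.~\cite{DHLZ}, its $(p,q)$ integrand at $z$ equals, up to a power of $|z|$, the $(p,q_m)$ integrand of $f$ at $z^m$, where $q_m=p+(q-p)/m$. This holds for each realization of $f$, which gives the following.

\begin{corollary}
Theorems \ref{thm:moments}, \ref{thm:upper}, \ref{thm:lower} and Corollary \ref{cor:ldp} hold for $f^{[m]}$, with $q$ replaced by $q_m$ and $1-r$ by $|1-r|$. The case $m=-1$ is the bounded exterior map of Ref.~\cite{BS}.
\end{corollary}

Finally, Section~\ref{sec:functions} shows that, for every $\kappa>0$,
\[
\lim_{n\to\infty}\frac{\beta^{(n)}(p,q)}n=\max\{\bar\beta(p),\,-p-1,\,p-1,\,3p-2q-1\}.
\]
The last three entries are the linear pieces of the universal generalized spectrum described in Ref.~\cite[Section 6]{DHLZ}. By Theorem~\ref{thm:upper}, each of them is approached by every $\SLE_\kappa$ with at least polynomial probability. Any exponent above both these pieces and the almost sure bulk spectrum is superpolynomially unlikely.

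\end{document}
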